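# Capillary pinch-off in two-phase Stokes flow with slip between phases at every viscosity ratio

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider two Stokes fluids in three dimensions that slip freely along a moving interface with surface tension. For every pair of positive viscosities, we construct an unforced classical solution in which a thread of one fluid breaks at a single point in finite time. The neck radius vanishes linearly in time, and the neck approaches a similarity profile whose axial exponent $\beta\in(0,1/2)$ depends only on the viscosity ratio. The proof rests on a stability estimate for the stationary two-phase problem with a constant independent of the neck radius, and on a sign condition for the group velocity of short interfacial waves.

## 1 Introduction

A sharp interface between two fluids may change its topology, and this is one of the main reasons for computing it on a mesh that does not follow it. Olshanskii, Quaini and Sun [1] analyzed such an unfitted method for the two-phase Stokes problem with slip between phases. Their estimates are uniform in the viscosity ratio and in the slip coefficient $f\ge0$, but they concern a fixed smooth interface. Two questions come up once the interface is allowed to move. Does the model change topology in finite time? If so, in what sense is the stationary problem stable as that time approaches?

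Earlier work on breakup is of two kinds. The first uses asymptotics, computation and one-dimensional models; see the review [2]. Papageorgiou [3] found a similarity solution for a viscous thread without an ambient fluid, and Renardy [4] proved breakup for the corresponding one-dimensional model. Doshi et al. [5] described the opposite limit of an inviscid thread. Lister and Stone [6] studied two viscous fluids without slip. The second kind consists of theorems on full free boundary problems. A single viscous fluid can touch itself across a vacuum [7, 8], whereas a second fluid prevents such a splash in the setting of [9]. Pinch-off has recently been proved for surface diffusion [10]. We know of no earlier proof of unforced pinch-off that applies to two fluids of comparable viscosities.

In this paper, we prove that the model of [1] with $f=0$ pinches off for all viscosities $\mu_\pm>0$ and every surface tension coefficient $\sigma>0$. The radius $R(z,t)$ of the thread satisfies
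$$
\min_z R(z,t)\sim\frac{\sigma\,(T-t)}{4(\mu_++3\mu_-)(\beta+\theta)},\qquad R(z,T)\sim C|z|^{1/\beta},\qquad \theta=\frac{3\mu_-}{\mu_++3\mu_-}.
$$
The precise statement is Theorem 5.4. The solution is axisymmetric, and its analytic initial shape is part of the construction. We do not treat $f>0$.

Comparable viscosities cause a specific difficulty. The inner fluid leaves the neck at a speed of order $(T-t)^{\beta-1}$, while the outer fluid hardly moves along the axis. A disturbance of the interface is carried at a fraction $\Theta(k)$ of the inner speed, where $k$ is its wavenumber in units of the local radius. Since $\Theta$ is not constant, no change of coordinates removes this transport. We show that $(k\Theta)'>0$, so waves of every length travel away from the neck. This gives a coercive estimate in spaces of analytic functions.

Shrinking domains of analyticity are the classical tool of Cauchy–Kovalevskaya theory [11]. The idea of obtaining damping from high derivatives, and treating what is left as a compact perturbation, is taken from work on self-similar blow-up such as [12].

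Section 2 introduces the problem and constructs the similarity profile. Stability of the stationary problem is proved in Section 3. Section 4 deals with consistency and linearization. In Section 5 we estimate the difference between the exact and approximate interfaces and prove the main theorem. Section 6 contains concluding remarks.

## 2 Problem definition

Write $\mathbf x=(\mathbf x',z)\in\mathbb R^3$ and $r=|\mathbf x'|$, with cylindrical frame $\mathbf e_r,\mathbf e_\phi,\mathbf e_z$. The interface $\Gamma=\{r=R(z,t)\}$ separates $\Omega^-=\{r<R\}$ from $\Omega^+=\{r>R\}$. Set
$$
\mathbf N=\mathbf e_r-R'\mathbf e_z,\quad \mathbf t=\mathbf e_z+R'\mathbf e_r,\quad \mathbf n=\frac{\mathbf N}{|\mathbf N|},\quad \kappa=\frac1{R|\mathbf N|}-\frac{R''}{|\mathbf N|^3},
$$
and let $\mathbf P=\mathbf I-\mathbf n\otimes\mathbf n$. With $\boldsymbol\sigma^\pm=-p^\pm\mathbf I+2\mu_\pm\mathbf D(\mathbf u^\pm)$, the equations are
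$$
\nabla\cdot\boldsymbol\sigma^\pm=0,\qquad\nabla\cdot\mathbf u^\pm=0\qquad\text{in }\Omega^\pm,\tag{2.1}
$$
$$
\mathbf u^+\cdot\mathbf n=\mathbf u^-\cdot\mathbf n,\quad \mathbf P\boldsymbol\sigma^\pm\mathbf n=f\,\mathbf P(\mathbf u^+-\mathbf u^-),\quad \mathbf n\cdot(\boldsymbol\sigma^+-\boldsymbol\sigma^-)\mathbf n=\sigma\kappa\quad\text{on }\Gamma,\tag{2.2}
$$
$$
R_t=V[R]:=\mathbf u^+\cdot\mathbf N.\tag{2.3}
$$
From now on $f=0$. All fields are invariant under rotations about the axis, reflections in planes containing the axis, and the reflection $z\mapsto-z$. At infinity the thread is a cylinder of radius $R_\infty$ at its Laplace pressure. That is, $R-R_\infty$, $\nabla\mathbf u^\pm$, $p^+$ and $p^--\sigma/R_\infty$ are square integrable, and $\mathbf u^+\in L^6$.

After multiplying time by $\sigma/(2\mu_+)$, we may assume $\mu_+=1$ and $\sigma=2$. Let $\lambda=\mu_-/\mu_+$, so that $\theta=3\lambda/(1+3\lambda)\in(0,1)$. We put $\mathbf S(\mathbf u,p)=-p\mathbf I+2\mathbf D(\mathbf u)$ and redefine $p^-$ so that
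$$
\boldsymbol\sigma^-=\lambda\mathbf S(\mathbf u^-,p^-)-2R_\infty^{-1}\mathbf I .
$$

### 2.1 Slender approximation

For even functions $R>0$ and $V$, define
$$
U=-\frac2{R^2}\int_0^zRV,\qquad e=V+UR'=-\tfrac12RU',\qquad \Pi=-12\int_z^\infty\frac{R'e}{R^2},
$$
$$
\mathcal E(R,V)=V+1-\frac R{R_\infty}+\lambda\Big(3e+\frac{R\Pi}2\Big).\tag{2.4}
$$
Here $U$ and $\Pi$ represent the mean axial velocity and stress in the thread. We will see in Section 4 that $\mathcal E=0$ is the leading order normal stress balance. If $V=R_t$, then $e/R=(\partial_t+U\partial_z)\log R$. With $W=R'/R$, differentiation gives
$$
(\mathcal E/R)'=(1+3\lambda)\big(W_t+\theta UW'-(1-\theta)W/R\big).\tag{2.5}
$$

For a parameter $\varepsilon>0$, we use the variables
$$
\tau=T-t,\qquad \ell_0=(\tau/\varepsilon)^\beta,\qquad \xi=z/\ell_0,\qquad\langle\xi\rangle=(1+\xi^2)^{1/2}.
$$

**Lemma 2.1.** *For every $\theta\in(0,1)$ there are $\beta\in(0,1/2)$ and an even analytic function $H>0$ such that $h_*=\tau H(\xi)$ solves $\mathcal E(h_*,\partial_th_*)=0$ with $R_\infty=\infty$. The corresponding velocity is $U=(\ell_0/\tau)\,\mathcal U(\xi)$. With $m=1/\beta$,*
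$$
H(0)=\frac{1-\theta}{2(\beta+\theta)},\qquad \mathcal U'(0)=2,\qquad H',\,\mathcal U>0\ \text{ for }\xi>0,\qquad H\sim H_\infty\xi^m\ \text{ as }\xi\to\infty .
$$
*The functions $(H/\langle\xi\rangle^m)^{\pm1}$, $\partial_th_*$ and $H\mathcal U/\langle\xi\rangle$ have bounded holomorphic extensions to a region $|\mathrm{Im}\,\xi|<c_0\langle\mathrm{Re}\,\xi\rangle$.*

**Proof.** Put $v=\mathcal U/\xi$, $P=\xi H'/H$ and $w=(1-\theta)/H$. Let a dot denote $\xi\,d/d\xi$. The relation $e=-RU'/2$ and the vanishing of (2.5) read
$$
\dot v=2(1-\beta P)-(1+2P)v,\qquad \dot P=gP,\qquad\dot w=-Pw,\qquad g=\frac{\theta v+w}{\beta+\theta v}.
$$
The equilibrium $(v,P,w)=(2,0,w_0)$ with $w_0=2(\beta+\theta)$ has eigenvalues $-1,0,2$. Its strong unstable manifold gives a solution with $P\sim\xi^2$ that is analytic in $\xi^2$ and continuous in $\beta$.

While $\beta P<1$, we have $v>0$, $\dot P>0$ and $\dot w<0$. Also $\dot v<0$, since $\ddot v=-(1+2P)\dot v-2(\beta+v)\dot P$. The quotients $q=(1-\beta P)/w$ and $\varrho=v/w$ satisfy
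$$
\dot q=P\Big(q-\frac{\beta g}w\Big),\qquad\dot\varrho=2q-(1+P)\varrho,\qquad \frac{\beta g}w=1-\frac{\theta v}{\beta+\theta v}\Big(1-\frac\beta w\Big)\le1+\varrho .\tag{2.6}
$$

Let $\mathcal S_1$ be the set of $\beta$ for which $\beta P$ reaches $1$. It is open because the crossing is transversal. For $\beta=1/2$, both $q$ and $\beta g/w$ start at $1/w_0$, and $\beta g/w>1/w_0$ afterwards. Thus $q-1/w_0$ becomes negative and then decreases exponentially in $\log\xi$. Hence $1/2\in\mathcal S_1$.

If $\beta\notin\mathcal S_1$, the solution is global and $P$ has a finite limit. So $g$ is integrable in $\log\xi$ at infinity. This forces $v\to0$, and the first equation gives $P\to m$.

By (2.6), $\dot q-\dot\varrho\ge(P-2)q+\varrho-P$. The open region
$$
P>2,\qquad q-\varrho>P/(P-2)
$$
is therefore forward invariant. Let $\mathcal S_2$ be the set of $\beta$ whose orbit enters this region while $\beta P<1$. It is open and disjoint from $\mathcal S_1$.

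We claim that $\mathcal S_2$ contains all small $\beta$. While $\beta P\le1/2$, the inequality $\dot v<0$ gives $v>1/(1+2P)$, so $g\le C(1+P)$ with $C=C(\theta)$. Moreover $dw/dP=-w/g$, and $dv/dP\le-v/g$ if $P\ge20$ and $v\ge1/10$. Hence $v,w\le1/10$ at some value $P=P_1\ge20$ independent of $\beta$, provided $\beta P_1\le1/2$. At that point $q-\varrho\ge4$, which proves the claim.

By connectedness, some $\beta\in(0,1/2)$ lies in neither set. For this value $P\to m>2$, and $q-\varrho$ is bounded above. Then $\dot\varrho\le C+(1-P)\varrho$, so $\varrho$ and $q$ are bounded. This bounds $\partial_th_*=-(1-\theta)q$ and $H\mathcal U/\xi=(1-\theta)\varrho$. Since $m-P=mqw$, we also get $H\sim H_\infty\xi^m$.

By (2.5), $\mathcal E/h_*$ is constant in $z$, and it tends to zero at infinity. Finally, the orbit stays in a compact set where the vector field is analytic. It therefore extends to a strip in $\log\xi$, and the linear equations for $w,q,\varrho$ preserve their bounds there. $\square$

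### 2.2 Reference interface and norms

Let $\varepsilon$ and $\ell_0$ be small. We take $R_\infty=\varepsilon$ and look for $R=h(1+\eta)$, where
$$
h=\frac{h_*}{1+h_*/\varepsilon}.
$$
With $\ell=\ell_0\langle\xi\rangle=(\ell_0^2+z^2)^{1/2}$, we have
$$
h\approx\varepsilon\min(\ell,1)^m,\qquad |h'|\lesssim h/\ell\lesssim\varepsilon\min(\ell,\ell^{-1}),\qquad|(\ell\partial_z)^j\log h|\le C_j\quad(j\ge1).\tag{2.7}
$$
Implicit constants never depend on $\varepsilon$ or $\tau$. Unless stated otherwise, $\Gamma$ and $\Omega^\pm$ now refer to $h$.

Let $y=\int_0^zdz/h$, so that $\partial_y=h\partial_z$, and let $D=-i\partial_y$. For $a\in(0,1/2)$, put $\omega_a=1+\ell^{-1-2a}$ and
$$
\|\varphi\|_j^2=\sum_{i\le j}\int\omega_a|\partial_y^i\varphi|^2\,dz .
$$
In the bulk, cover $\Omega^\pm$ with bounded overlap by balls with centers $\mathbf x_i$ and radii $h_i=h(z_i)$, and set
$$
\|G\|_{\Omega^\pm}^2=\sum_i\big(1+(\ell_0+|\mathbf x_i|)^{-1-2a}\big)\,h_i^3\,\|G(\mathbf x_i+h_i\,\cdot)\|_{H^{3/2}}^2 .
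$$

We will repeatedly commute weights with operators on a straight cylinder. By (2.7), the integral of $dz/\ell$ between two points is at most $C\log(1+\varepsilon|y-y'|)$. So if $\varphi$ is a product of powers of $h,\ell,\omega_a$, then
$$
|\varphi(y)/\varphi(y')-1|\lesssim\varepsilon|y-y'|(1+|y-y'|)^C,
$$
and the $y$-derivatives of $\log\varphi$ are $O(\varepsilon)$. Let $\mathcal P$ be a $y$-translation invariant operator, bounded between Sobolev spaces, whose kernel is smooth and rapidly decreasing off the diagonal. A partition into unit intervals and Schur's test give
$$
\varphi\,\mathcal P\varphi^{-1}-\mathcal P=O_{\mathcal P}(\varepsilon).\tag{2.8}
$$
In particular, for small $\varepsilon$ the weighted and unweighted norms of $\mathcal P$ are comparable.

## 3 Stability

With $\boldsymbol\Sigma^\pm=\mathbf S(\mathbf u^\pm,p^\pm)-\mathbf F^\pm$, we study the linear problem
$$
\begin{gathered}
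\nabla\cdot\boldsymbol\Sigma^\pm=0,\qquad\nabla\cdot\mathbf u^\pm=d^\pm\qquad\text{in }\Omega^\pm,\\
\boldsymbol\Sigma^+\mathbf N-\lambda\boldsymbol\Sigma^-\mathbf N=\mathbf g,\qquad \mathbf t\cdot\boldsymbol\Sigma^-\mathbf N=g_t,\qquad(\mathbf u^--\mathbf u^+)\cdot\mathbf N=v\qquad\text{on }\Gamma .
\end{gathered}\tag{3.1}
$$
The load is measured by $\|\mathbf g\|_*=\|hg_r\|_1+\|h^{3/4}\ell^{1/4}g_z\|_1$.

Both phases can be covered by rotationally symmetric cells of diameter comparable to $\max(r,h)$, which are uniformly Lipschitz after scaling. The curl of a symmetric field has zero mean on such a cell. Korn's inequality therefore holds on each cell in the form $\|\nabla\mathbf u\|_{L^2}\lesssim\|\mathbf D(\mathbf u)\|_{L^2}$. An outer field can also be extended to $\Omega^-$, with its gradient on each inner cell bounded by its gradient on the adjacent outer cells.

We use the local estimates of [13] for the Stokes system with traction or slip conditions, interpolated to fractional order. At unit scale, they bound $(\nabla\mathbf u,p)$ in $H^{3/2}$ by its $L^2$ norm on a larger set, the $H^{3/2}$ norms of $\mathbf F$ and $d$, the $H^1$ norm of the traction data, and the $H^2$ norm of the normal velocity data. It thus suffices to prove weighted $L^2$ estimates.

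**Lemma 3.1.** *The outer problem with $\boldsymbol\Sigma^+\mathbf N=\mathbf g$ has a unique solution, and*
$$
\|\nabla\mathbf u\|_{\Omega^+}+\|p\|_{\Omega^+}+\|\mathbf u\cdot\mathbf N\|_2+\varepsilon^{-1/2}\|(h/\ell)u_z\|_2\lesssim\|\mathbf F\|_{\Omega^+}+\|d\|_{\Omega^+}+\|\mathbf g\|_* .
$$

**Proof.** Integrate along radii from $r=h$ to $r\approx\ell$ and use Hardy's inequality in $\mathbb R^3$. Together with $|u_r|\le r|\nabla\mathbf u|$, this gives the trace bound
$$
\int\Big(u_r^2+\frac{u_z^2}{\log(\ell/h)}\Big)\Big|_{r=h}dz\lesssim\|\nabla\mathbf u\|^2_{L^2(\Omega^+)} .
$$
So the load is a bounded functional. Korn's inequality gives coercivity. For the inf-sup condition, extend a pressure $q$ by zero and test with $\nabla\Delta^{-1}q$. This proves existence, uniqueness and the estimate without weights. Since $\omega_a(h/\ell)^2\log(\ell/h)\lesssim\varepsilon$, the trace terms in the lemma follow once the bulk terms are bounded.

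It remains to treat the weight in the unit ball. There we remove the load by adding to $\mathbf F$ the divergence-free tensor
$$
g_r(h/r)^2(\mathbf e_r\otimes\mathbf e_r-\mathbf e_\phi\otimes\mathbf e_\phi)+g_z(h/r)\,\mathbf e_z\otimes\mathbf e_r,
$$
whose weighted $L^2$ norm is at most $C\|\mathbf g\|_*$. Extend $\mathbf u$ to $\Omega^-$, and extend $p,\mathbf F,d$ by zero.

Let $B_\rho$ be the ball about the origin of radius $\rho\in[\ell_0,1]$. Denote by $M(\rho)$ and $\mathsf d(\rho)$ the $L^2(B_\rho)$ norms of $(\nabla\mathbf u,p)$ and $(\mathbf F,d)$, and put $M^-(\rho)=\|\nabla\mathbf u\|_{L^2(B_\rho\cap\Omega^-)}$. Let $(\mathbf w,\pi)$ solve in $\mathbb R^3$
$$
\nabla\cdot\mathbf S(\mathbf w,\pi)=\nabla\cdot\big(1_{B_\rho}(\mathbf F+2\cdot1_{\Omega^-}\mathbf D(\mathbf u))\big),\qquad\nabla\cdot\mathbf w=1_{B_\rho}\nabla\cdot\mathbf u .
$$
We have $|B_\rho\cap\Omega^-|\lesssim\varepsilon^2\rho^3$. The Calderón–Zygmund estimates in $L^2$ and $L^{6/5}$ give
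$$
\|(\nabla\mathbf w,\pi)\|_{L^2}\lesssim\mathsf d+M^-,\qquad\|\mathbf w\|_{L^2}\lesssim\rho(\mathsf d+\varepsilon^{2/3}M).
$$
The remainder $(\mathbf u^0,p^0)=(\mathbf u-\mathbf w,p-\pi)$ solves the homogeneous Stokes system in $B_\rho$. So $|\nabla\mathbf u^0|+|p^0|\lesssim\rho^{-3/2}(M+\mathsf d)$ in $B_{\rho/2}$, and for $\vartheta\le1/2$,
$$
M(\vartheta\rho)\lesssim\vartheta^{3/2}M(\rho)+\mathsf d(\rho)+M^-(\rho).\tag{3.2}
$$

For $\boldsymbol\varphi\in H_0^1(B_{\rho/2})$, the weak formulation gives
$$
\int_{\Omega^+}\mathbf S(\mathbf w,\pi):\nabla\boldsymbol\varphi=\int_{\Omega^+}\mathbf F:\nabla\boldsymbol\varphi+\int_{\Omega^-}\mathbf S(\mathbf u^0,p^0):\nabla\boldsymbol\varphi .
$$
Take $\boldsymbol\varphi$ to be $\mathbf w$ times a cut-off, and use $\nabla\cdot\mathbf w=d$ in $\Omega^+\cap B_\rho$. With the pointwise bound for $\nabla\mathbf u^0$ and Korn's inequality, we obtain
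$$
M^-(\rho/8)^2\lesssim\|\mathbf D(\mathbf u)\|^2_{L^2(B_{\rho/4}\cap\{h<r<4h\})}\lesssim(M+\mathsf d)(\mathsf d+\varepsilon^{2/3}M).
$$
Insert this in (3.2) at radius $\rho/8$. Choosing $\vartheta$ and then $\varepsilon$ small gives $M(\vartheta\rho/8)\le(\vartheta/8)M(\rho)+C\mathsf d(\rho)$. Since $1+2a<2$, we may square, multiply by $\rho^{-1-2a}$, and sum over $\rho=(\vartheta/8)^j\ge\ell_0$. This is the weighted estimate. $\square$

For an inner solution, let $U$ and $\Pi$ be the means of $u_z$ and $\Sigma_{zz}$ over a cross-section, and let $\Sigma_n=\mathbf e_r\cdot\boldsymbol\Sigma^-\mathbf N$. Then $\boldsymbol\Sigma^-\mathbf N=\Sigma_n\mathbf N+g_t\mathbf e_z$.

**Lemma 3.2.** *The inner problem with $\mathbf u\cdot\mathbf N=V$ and $\mathbf t\cdot\boldsymbol\Sigma^-\mathbf N=g_t$ has a unique solution. With $K=\|\mathbf F\|_{\Omega^-}+\|d\|_{\Omega^-}+\|V\|_2$,*
$$
\|\nabla\mathbf u\|_{\Omega^-}+\|(h/\ell)u_z\|_2+\|h(\Sigma_n-\Pi)\|_1\lesssim K+\|hg_t\|_1,\tag{3.3}
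$$
$$
h\Pi'=2h'(\Sigma_n-\Pi)-2g_t,\qquad\|p\|_{\Omega^-}+\|h\Pi\|_1\lesssim K+\|\ell g_t\|_1 .\tag{3.4}
$$

**Proof.** On $z>0$, the functions $\omega_a^{\pm1/2}/h$ are decreasing up to constants. The classical Hardy inequalities therefore give
$$
\Big\|\frac1{h\ell}\int_0^zh\varphi\Big\|_0+\Big\|h\int_z^\infty\frac\varphi{h\ell}\Big\|_0\lesssim\|\varphi\|_0 .\tag{3.5}
$$
Conservation of mass determines $U$ through $(h^2U/2)'=\int_0^hd\,r\,dr-hV$ and $U(0)=0$. The field
$$
\mathbf u^0=U\mathbf e_z+\Big(\frac1r\int_0^rd\,r\,dr-\frac r2U'\Big)\mathbf e_r
$$
has the required divergence and normal trace. By (3.5), $\|(h/\ell)U\|_0$ and the weighted $L^2$ norm of $\nabla\mathbf u^0$ are at most $CK$.

The difference $\mathbf w=\mathbf u-\mathbf u^0$ is solenoidal and tangential, and it has zero flux through every section. For such fields, Poincaré's inequality holds on each section with constant $Ch$. The Lax–Milgram lemma determines $\mathbf w$.

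If $\psi$ is the stream function of $\mathbf w$, test with the field whose stream function is $\omega_a\psi$. Its gradient differs from $\omega_a\nabla\mathbf w$ by a relative error $O(\varepsilon)$ in $L^2$ of each section. Korn's inequality then gives the weighted bound for $\nabla\mathbf w$. Now apply the local estimates after subtracting a constant pressure and the translation $U(z_i)\mathbf e_z$. The translation changes the normal data by $U(z_i)h'$, which is already controlled. This proves (3.3).

Integrating the axial momentum equation over a section gives the identity in (3.4). We fix the pressure constant by $\Pi(\infty)=0$, and (3.5) completes the proof. $\square$

On the unit cylinder, a normal velocity $e^{iky}$ with zero shear stress produces the normal stress $2A^-(k)e^{iky}$ inside and $-2A^+(k)e^{iky}$ outside. These symbols are positive and even, and they are given by the classical formulas [14, 15]
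$$
A^-=\mathsf I^2-1-k^2,\qquad A^+=1+k^2-\mathsf K^2,\qquad \mathsf I=\frac{kI_0(k)}{I_1(k)},\qquad\mathsf K=\frac{kK_0(k)}{K_1(k)} .
$$
Both are elliptic of order one at infinity, with $A^-(0)=3$ and $A^+(0)=1$.

The symbol $A^+$ is only finitely differentiable at zero, so we smooth it there. Fix a smooth cut-off $\chi$ equal to $1$ on $[0,2]$ and $0$ on $[3,\infty)$. For small $k_0>0$, define
$$
\frac1{\tilde A^+}=\chi(|k|/k_0)+\frac{1-\chi(|k|/k_0)}{A^+},\qquad\Theta=\frac{\lambda A^-}{\tilde A^++\lambda A^-}.
$$

**Lemma 3.3.** *We have $\Theta(0)=\theta$ and $(k\Theta)'>0$. The functions $(k\partial_k)^j\Theta$ are bounded uniformly in $k_0$.*

**Proof.** Near zero, $(k\partial_k)^j(\Theta-\theta)=O(k^2)$ uniformly in $k_0$, which settles the range $|k|\le3k_0$. Elsewhere $1/(k\Theta)=1/k+A^+/(\lambda kA^-)$. So it suffices to show that $A^-$ increases and $A^+/k$ decreases for $k>0$.

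The Riccati equation $k\mathsf I'=2\mathsf I+k^2-\mathsf I^2$ gives
$$
k(A^-)'=2(\mathsf I-1)\Big(\frac{\mathsf I^2}{\mathsf I-1}-1-A^-\Big).
$$
The function $\mathsf I=2+2\sum_nk^2/(k^2+j_{1,n}^2)$ increases from $2$. Thus $A^-$ relaxes towards an increasing function with the same initial value. It stays below that function, and hence increases.

For the outer symbol, put $n=1+2\mathsf K>1$ and $G=A^+-n/2-3/(2n)$. From $k\mathsf K'=n-A^+$ we find $k(A^+)'-A^+=nG$. At a zero of $G$,
$$
kG'=9(n^2-1)/(2n^3)>0 .
$$
If $G\ge0$ somewhere, then $A^+/k$ increases from that point on. This contradicts the expansion $A^+=k+9/(8k)+O(k^{-2})$. $\square$

In Sections 3 and 4, $o(1)$ denotes a quantity that becomes arbitrarily small when first $k_0$ and then $\varepsilon$ are chosen small.

**Lemma 3.4.** *Let $\mathbf F=0$ and $d=0$. In Lemma 3.1 with $g_z=0$, and in Lemma 3.2 with $e=V+Uh'$, respectively,*
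$$
\|\mathbf u\cdot\mathbf N+\tfrac12\tilde A^+(D)^{-1}(hg_r)\|_2\le o(1)\|hg_r\|_1,
$$
$$
\|h(\Sigma_n-\Pi)-2A^-(D)e\|_1\le o(1)\big(\|V\|_2+\|\ell g_t\|_1\big).
$$

**Proof.** We first construct, for the unit cylinder, a velocity $\bar{\mathbf u}$, a pressure $\bar p$ and an exactly divergence-free tensor $\bar{\mathbf T}$.

Outside, split the load $h^2g_r$ by the multiplier $\chi(|D|/k_0)$. For the low frequency part $\bar g$, take $\bar p=0$ and
$$
\bar{\mathbf u}=-\frac{\bar g\,\chi(k_0r)}{2r}\mathbf e_r,\qquad\bar T_{rr}=\frac{\bar g\,\chi(k_0r)}{r^2},\qquad\bar T_{\phi\phi}=\partial_r(r\bar T_{rr}),
$$
with the other entries zero. Then $\mathbf S(\bar{\mathbf u},\bar p)-\bar{\mathbf T}$ and $\nabla\cdot\bar{\mathbf u}$ have relative size $O(k_0|\log k_0|^{1/2})$.

For the high frequency part take the exact solution, which decays exponentially in $r$, and cut it off at a large radius. The divergence of the truncated stress is removed by integration in $y$, since $|k|\ge k_0$. The resulting errors are as small as we wish.

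Inside, take the exact solution with normal velocity $he$ and zero mean axial stress. Let $\bar{\mathbf T}$ be its stress, and let $\bar{\mathbf u}$ be its velocity minus the mean axial velocity. The symbols of these fields are smooth also at $k=0$. Indeed, $\bar{\mathbf u}$ is $r(he)\mathbf e_r$ plus a correction with zero flux, and the correction solves a coercive problem depending analytically on $k$.

Now transplant these fields by $\Psi(\mathbf x)=(\mathbf x'/h,y)$:
$$
\mathbf u^a=h^{-1}\bar{\mathbf u}\circ\Psi,\qquad p^a=h^{-2}\bar p\circ\Psi,\qquad\mathbf T=(\bar{\mathbf T}\circ\Psi)\,\mathrm{cof}\nabla\Psi .
$$
Inside, we add $U\mathbf e_z$ to $\mathbf u^a$. The tensor $\mathbf T$ is divergence-free by the Piola identity, and $\mathbf T\mathbf N=h^{-2}\bar{\mathbf T}\mathbf e_r$. On the supports, $\nabla\Psi=h^{-1}(\mathbf I+O_{k_0}(\varepsilon))$.

By (2.8), the difference between the exact and transplanted solutions therefore has data of relative size $o(1)$, with $\mathbf F=\mathbf T-\mathbf S(\mathbf u^a,p^a)$. Lemma 3.1 and (3.3) give the result. $\square$

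The mean quantities $X=hU/(2\ell)$ and $Y=h\Pi$ will satisfy a system of ordinary differential equations. With $P=\ell h'/h$, it reads
$$
\begin{aligned}
\ell X'&=((2\theta-1)P-\ell')X+\theta Y/6+f_1,\\
\ell Y'&=24(1-\theta)P^2X+(1-2\theta)PY+f_2,
\end{aligned}\qquad X(0)=0.\tag{3.6}
$$

**Lemma 3.5.** *System (3.6) has a unique solution with $\|(X,Y)\|_0\lesssim\|(f_1,f_2)\|_0$. The same holds for $h_*$ with the weight $\ell^{-1-2a}$. With the profile fixed, $\theta$ in (3.6) may range over any compact subset of $(0,1)$.*

**Proof.** We have
$$
(\ell XY)'=\theta Y^2/6+24(1-\theta)P^2X^2+f_1Y+f_2X,\qquad (h\ell X)'/h=2\theta PX+\theta Y/6+f_1 .
$$
These identities and the unweighted form of (3.5) give the estimate without weights. They also show that the second order problem for $h\ell X$ is coercive, which gives existence.

For $h_*$, use the variable $x=\operatorname{arsinh}\xi$. The coefficient matrix converges as $x\to\infty$. Its limit has eigenvalues $-1/2\pm\rho$, where
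$$
\rho^2=\tfrac14+m(m+1-2\theta)>(m-\tfrac12)^2 .
$$
So $a$ lies strictly between the eigenvalues. The problem in $L^2(\mathbb R_+,e^{-2ax}dx)$ with one boundary condition is then Fredholm of index zero. An element of its kernel has $\ell XY\to0$, and it vanishes by the first identity. This proves the claim for $h_*$.

The coefficients for $h$ and $h_*$ differ by $O(\ell^m)$. Apply the estimate for $h_*$ to $\chi(|z|/z_1)(X,Y)$, with a fixed $z_1$ small enough to absorb this difference. The cut-off terms and the region $|z|>z_1$ are controlled by the unweighted estimate. $\square$

**Theorem 3.6.** *For small $\varepsilon$, problem (3.1) has a unique solution. Let*
$$
V=\mathbf u^+\cdot\mathbf N,\qquad K_0=\sum_\pm\big(\|\mathbf F^\pm\|_{\Omega^\pm}+\|d^\pm\|_{\Omega^\pm}\big)+\|\mathbf g\|_*,\qquad K_1=K_0+\|\ell g_t\|_1+\|v\|_2 .
$$
*Then, uniformly in the neck radius,*
$$
\sum_\pm\big(\|\nabla\mathbf u^\pm\|_{\Omega^\pm}+\|p^\pm\|_{\Omega^\pm}+\|(h/\ell)u_z^\pm\|_2\big)+\|V\|_2\lesssim K_1 .\tag{3.7}
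$$
*If moreover $v=\ell\varphi'$ and $g_t=\psi'$, then*
$$
\|V+\Theta(D)v\|_2\lesssim K_0+\|\varphi\|_2+\|\psi\|_0+o(1)K_1 .\tag{3.8}
$$

**Proof.** By Lemmas 3.1 and 3.2, it suffices to bound $V$. The data in $K_0$ contribute $O(K_0)$ to $h\Sigma_n$ and to $V$. Let $U,\Pi,e$ belong to the inner solution with normal velocity $V+v$, shear $g_t$ and no bulk data. By Lemma 3.4, up to errors $O(K_0)+o(1)(\|V\|_2+K_1)$,
$$
V=-\tfrac\lambda2\tilde A^+(D)^{-1}\big(Y+2A^-(D)e\big),\qquad e=V+v+2PX .
$$
By Lemma 3.2, $\partial_y(PX)$ and $\partial_yY$ have relative size $O(\varepsilon)$. Multipliers acting on $PX$ and $Y$ may thus be replaced by their values at zero. With errors of the same size,
$$
V=-\Theta(D)v-2\theta PX-\theta Y/6 .\tag{3.9}
$$
Substitute this into $(h\ell X)'=-h(V+v)$ and (3.4). We obtain (3.6) with
$$
f_1=-(1-\Theta(D))v,\qquad f_2=4PA^-(D)(1-\Theta(D))v-2\ell g_t,
$$
again up to such errors. Lemma 3.5 and (3.9) give $\|V\|_2\lesssim K_1+o(1)\|V\|_2$, and (3.7) follows.

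For existence, keep $h$ fixed and vary the coupling constant in (3.1) from $0$ to $\lambda$. For small values, Lemmas 3.1 and 3.2 give a solution by a Neumann series. Beyond these values (3.7) is uniform, so the method of continuity applies.

Under the additional assumption, $v=\partial_y(\ell\varphi/h)-h(\ell/h)'\varphi$. Since $\partial_y$ commutes with multipliers, we can write $f_i=\ell G_i'+G_i^0$ with $\|G_i\|_0+\|G_i^0\|_0\lesssim\|\varphi\|_2+\|\psi\|_0$. Apply Lemma 3.5 to $(X-G_1,Y-G_2)$ and use (3.9). $\square$

## 4 Consistency and linearization

### 4.1 Analytic norms

Let $\delta\in(0,1/10]$; its value will be fixed in Lemma 5.2. Define $Z=b(\xi)\partial_\xi$ by
$$
b(0)=1,\qquad\frac{b'}b=\frac\xi{\langle\xi\rangle^2}\Big(1-\langle\xi\rangle^{-2\delta}-\Lambda\langle\xi\rangle^{-2}\Big).\tag{4.1}
$$
The constant $\Lambda$ depends only on $\lambda$ and will be fixed in (5.5). Since $b\approx\langle\xi\rangle$, the field $Z$ is comparable to $\ell\partial_z$.

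The flow $\phi_\zeta$ of $Z$ is holomorphic for $|\zeta|<\zeta_0$, uniformly in $z$. We extend it to the bulk by
$$
\Phi_\zeta(\mathbf x)=\Big(\mathbf x'+\chi\Big(\frac r{3h}\Big)\Big(\frac{h\circ\phi_\zeta}h-1\Big)\mathbf x',\ \phi_\zeta(z)\Big).
$$
For small $c>0$, write $G\circ\Phi_{c\zeta}=\sum_nG_n\zeta^n$ and set
$$
\|G\|_{a,\nu}^2=\sum_{n\ge0}(n+1)^{2\nu}\|G_n\|^2 .
$$
The norm on the right is $\|\cdot\|_2$ for functions of $z$, and the corresponding norm of Theorem 3.6 for solutions and data. On $\{r\le6h\}$ the maps $\Phi_\zeta$ form a flow, and there $G_n=c^nZ^nG/n!$.

The pull-back of (3.1) by $\Phi_\zeta$ has coefficients holomorphic in $\zeta$. It is an $O(|\zeta|)$ perturbation of (3.1) in the norms of Theorem 3.6, because the bulk coefficients change by $O(|\zeta|)$ and the slope changes by $O(|\zeta|h/\ell)$. Its inverse is therefore holomorphic in a fixed disc. Cauchy's estimates and Young's convolution inequality show that (3.7) holds in the norms $\|\cdot\|_{a,\nu}$ for all small $c$. The same is true of Lemma 3.5.

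Sobolev's inequality along the flow gives
$$
|\varphi(z)|\lesssim\min(\ell,1)^a\big(\|\varphi\|_0+\|Z\varphi\|_0\big).\tag{4.2}
$$
It gives the same bound for the scaled local norms of $\varphi$ and, on $\{r\le3h\}$, of $h\nabla\mathbf u$ and $hp$. In a Cauchy product we apply this to the factor of lower index. For $\nu\ge2$ we obtain
$$
\|\varphi G\|_{a,\nu}\le C_c\big(\|\varphi\|_{a,\nu}\|G\|_{\delta,2}+\|\varphi\|_{\delta,2}\|G\|_{a,\nu}\big),\tag{4.3}
$$
where $G$ is defined on $\Gamma$ or supported in $\{r\le3h\}$.

### 4.2 Expansion of the interface velocity

Let $V_0[R]$ denote the solution of $\mathcal E(R,V)=0$.

**Lemma 4.1.** *We have $\|V[h]-h_t\|_{2\delta,4}\lesssim1$. Moreover,*
$$
V[h(1+\eta)]=V[h]+B\eta+\sum_{j\ge2}\mathcal N_j(\eta,\dots,\eta),
$$
*where $B$ is linear and $\mathcal N_j$ is $j$-linear. With $\mathrm{ad}\,B=[Z,B]$,*
$$
\|(\mathrm{ad}^jB)\eta\|_2\le C^{j+1}j!\,\big(\|\eta\|_2+\|Z\eta\|_2\big),\qquad j\ge0,\tag{4.4}
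$$
$$
\|\mathcal N_j(\eta^1,\dots,\eta^j)\|_{2\delta,5/2}\le C_c^j\sum_i\|\eta^i\|_{2\delta,7/2}\prod_{l\ne i}\|\eta^l\|_{\delta,3}.\tag{4.5}
$$
*If $R=h(1+\eta)$ with $\|\eta\|_{2\delta,4}$ small, then $\|V[R]-V_0[R]\|_2\le C_c\varepsilon^{1/2}$.*

**Proof.** Suppose that $V$, $\ell R'/R$ and their $\ell\partial_z$ derivatives are bounded. With $U$ and $\Pi$ as in (2.4), consider
$$
\mathbf u^+=\frac{RV}r\frac{\ell^2}{\ell^2+r^2}\mathbf e_r,\qquad p^+=0,\qquad\mathbf u^-=U\mathbf e_z-\frac r2U'\mathbf e_r,\qquad p^-=2U'-\Pi ,
$$
and the divergence-free tensors
$$
\mathbf T^+=-\frac{2RV}{r^2}(\mathbf e_r\otimes\mathbf e_r-\mathbf e_\phi\otimes\mathbf e_\phi),\qquad\mathbf T^-=\Pi\mathbf I-3U'(\mathbf I-\mathbf e_z\otimes\mathbf e_z)-\frac r2\Pi'\mathbf e_z\otimes\mathbf e_r .
$$
Outside, $\mathbf S-\mathbf T^+$ and $\nabla\cdot\mathbf u^+$ are $O(h/(r(\ell+r)))$. Inside, $\mathbf S-\mathbf T^-=O(1/\ell)$ and $\nabla\cdot\mathbf u^-=0$. On the interface, the normal velocities differ by $O(h^2/\ell^2)$, we have $\mathbf T^-\mathbf N=(\Pi+6e/R)\mathbf N$, and
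$$
\mathbf T^+\mathbf N-\lambda\mathbf T^-\mathbf N-(2\kappa-2/\varepsilon)\mathbf N=-(2\mathcal E/R)\,\mathbf e_r+O(1/\ell).
$$
Apart from $\mathcal E$, these residuals have data norm at most $C\|(h/\ell)^{3/4}\|_0\lesssim\varepsilon^{3/4}$.

Take $(R,V)=(h,h_t)$. By Lemma 2.1, $\mathcal E=O(\ell^m(1+|\log\ell|))$ for $\ell\le1$, and $\mathcal E=O(\ell^{-m})$ for $\ell\ge1$. These bounds persist after pull-back by $\Phi_\zeta$. By Theorem 3.6, the exact solution for $h$ equals the explicit fields plus a remainder bounded in $\|\cdot\|_{2\delta,4}$. This proves the first claim.

By (4.2), the quantities $h\nabla\mathbf u^\pm$, $hp^\pm$ and $(h/\ell)u_z^\pm$ of this exact solution are bounded in the local norms near $\Gamma$, also after pull-back. In addition, $(h/\ell)u_z^+=O(\varepsilon^{1/2})$. For $\ell\le1$, the slip velocity $\bar u=u_z^--u_z^+$ satisfies
$$
(h/\ell)\big(\bar u-(\ell_0/\tau)\,\mathcal U\big)=O(\varepsilon^{1/2}+\ell^{2\delta}).\tag{4.6}
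$$

Next pull back the problem for $h(1+\eta)$ by $\mathbf x\mapsto\mathbf x+\eta\chi(r/h)\mathbf x'$. Let $\mathbf J$ be the Jacobian, and let
$$
\boldsymbol\Sigma=\big(-p\mathbf I+\nabla\mathbf u\,\mathbf J^{-1}+(\nabla\mathbf u\,\mathbf J^{-1})^T\big)\mathrm{cof}\,\mathbf J .
$$
We obtain (3.1) with
$$
\begin{gathered}
\mathbf F=\mathbf S-\boldsymbol\Sigma,\qquad d=(\mathbf I-\mathrm{cof}\,\mathbf J):\nabla\mathbf u,\qquad g_t=-(h\eta)'\Sigma_n,\qquad v=(h\eta)'(u_z^--u_z^+),\\
\mathbf g=(2\kappa-2/\varepsilon)(1+\eta)\big(\mathbf N-(h\eta)'\mathbf e_z\big).
\end{gathered}\tag{4.7}
$$
The interface velocity is $\mathbf u^+\cdot\mathbf N-(h\eta)'u_z^+$.

The data (4.7) are affine in the solution and analytic in $\eta$. Their norms in Theorem 3.6 involve only $\|\eta\|_2+\|Z\eta\|_2$, since $H^2$ is a multiplier of $H^{3/2}$ in three dimensions. Subtract the solution for $\eta=0$ and iterate, using (3.7) and (4.3). This gives the expansion and (4.5).

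The linear term conjugated by $\Phi_\zeta$ is holomorphic and bounded in a fixed disc, which gives (4.4). The same iteration shows that (3.7) holds for the interface $R$. Applying it to the explicit fields with $V=V_0[R]$ gives the last claim. $\square$

Let $B_*$ be the linearization of the slender velocity at $h_*$. It does not depend on time in the variable $\xi$. We write $L^2_a=L^2(\langle\xi\rangle^{-1-2a}d\xi)$.

**Lemma 4.2.**

*(i) We have $\|B\eta+\Theta(D)(\bar uh\eta')\|_2\le C\|\eta\|_2+o(1)\|Z\eta\|_2$.*

*(ii) The operator $B_*+\theta H\mathcal U\partial_\xi$ is bounded on $L^2_a$, and $B_*$ satisfies (4.4) in $L^2_a$.*

*(iii) Fix $L$ and $c$. As $\varepsilon,\ell_0\to0$, the difference $B(\eta/(1+z^2))-B_*\eta$ tends to zero in $L^2(|\xi|<L;\,d\xi)$, uniformly for $\sum_n(n+1)^8\|\eta_n\|^2_{L^2_{2\delta}}\le1$.*

**Proof.** The linear part of (4.7) has $K_0\lesssim\|\eta\|_2+\varepsilon^{3/4}\|Z\eta\|_2$. Up to terms bounded by $\|\eta\|_2$, it has $v=\ell(\bar uh\eta/\ell)'$ and $g_t=-(h\Sigma_n\eta)'$. So (i) follows from (3.7) and (3.8).

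For (ii), let $V_1,U_1,\Pi_1,e_1$ denote the variations of the quantities in (2.4) at $R=h_*$. Then
$$
\begin{gathered}
e_1=V_1+U_1R'+U(R\eta)',\qquad V_1+\lambda\big(3e_1+R(\Pi_1+\Pi\eta)/2\big)=0,\\
RU_1'=-2e_1+2e\eta,\qquad R^2\Pi_1'=12R'e_1+12e(R\eta'-R'\eta).
\end{gathered}
$$
Up to a term of size $\eta$, this gives (3.9) with $\Theta$ replaced by $\theta$ and $v=UR\eta'$. It also gives (3.6) with sources $\ell G_i'+G_i^0$, where $G_i$ and $G_i^0$ are bounded multiples of $\eta$. Lemma 3.5 and its pull-back prove (ii).

For (iii), let $B_0$ be the linearization of $V_0$ at $h$. By Lemma 3.5 and (4.3), $V_0$ has an expansion like that of $V$. For $\|\eta\|_{2\delta,4}=1$, compare the difference quotients of $V$ and $V_0$ with step $\varepsilon^{1/4}$. Lemma 4.1 gives $\|(B-B_0)\eta\|_0\le C_c\varepsilon^{1/4}$.

It remains to compare $B_0$, which depends only on $\ell_0$, with $B_*$. By (4.2), the coefficients of the system defining $B_0$ converge locally in $\xi$ to those for $B_*$ as $\ell_0\to0$. Its solutions are bounded in $L^2_{2\delta}$ and precompact on bounded intervals, and so are the admissible $\eta$. Every limit solves the system for $B_*$, whose solution is unique by Lemma 3.5. $\square$

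## 5 Error analysis

Let $s=-\log(\tau/\varepsilon)$, so that $\ell_0=e^{-\beta s}$. The derivative $\partial_s=\tau\partial_t$ is taken at fixed $z$. For $R=h(1+\eta)$, equation (2.3) becomes
$$
\mathcal L\eta:=\partial_s\eta-\mathcal B\eta=\frac\tau h\Big(V[h]-h_t+\sum_{j\ge2}\mathcal N_j(\eta,\dots,\eta)\Big),\qquad\mathcal B=\frac\tau h(B-h_t).\tag{5.1}
$$
We solve it for $s\ge s_0$, with $s_0$ large. Define
$$
\gamma=\langle\xi\rangle^{-2\delta}+\ell_0^{2\delta},\qquad(\varphi,\psi)=\sum_{j\le2}\int(1+\gamma)\,\omega_\delta\,\partial_y^j\varphi\,\partial_y^j\psi\,dz .
$$
Let $|\cdot|$ be the associated norm, and let $|\varphi|_\pm=|\gamma^{\pm1/2}\varphi|$. The analytic versions $|\cdot|_\nu$, $|\cdot|_{\pm,\nu}$ and $(\cdot,\cdot)_\nu$ are formed as in Section 4.1, with the decreasing radius $c(s)=c(1+\ell_0^{2\delta})$.

By (2.7), with $a=2\delta$,
$$
|\varphi|_+\approx\ell_0^\delta\|\varphi\|_2,\qquad \frac\tau h\lesssim\gamma\,\big(\langle\xi\rangle^{-1}+\ell_0\big),\qquad\frac\tau h\lesssim\langle\xi\rangle^{-2}+\ell_0^2 .\tag{5.2}
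$$
In particular, $|(\tau/h)\varphi|_-\lesssim|\varphi|_+$.

**Lemma 5.1.** *For every small $c$ there are $c_1,M>0$ such that, for all sufficiently small $\varepsilon$ and $\ell_0$,*
$$
\frac12\frac d{ds}|\eta|_3^2+c_1|\eta|_{+,7/2}^2\le\big(\mathcal L\eta+M\langle\xi\rangle^{-2}\eta,\ \eta\big)_3 .
$$

**Proof.** Fix a small $\iota>0$. With $\chi_L=\chi(|\xi|/L)$, put
$$
\mathcal T=\chi_L\,\mathcal U\,\partial_\xi\,\Theta(D)\,\chi_L,\qquad E=\mathcal B+\mathcal T .
$$
Choose $L$ large, and then $k_0$, $\varepsilon$ and $\ell_0$ small. For $|\xi|>L$ we use (4.4) and (5.2). For $|\xi|\le3L$ we use Lemma 4.2(i), (4.6) and (2.8). This gives
$$
|(E\varphi,\psi)|\le\iota\big(|\varphi|_++|Z\varphi|_+\big)|\psi|_++C_\iota|\varphi|_+\,|\psi/\langle\xi\rangle| .\tag{5.3}
$$

*The transport operator.* Put $\hbar=\tau/\ell_0$, which tends to zero. On bounded $\xi$-intervals, $\hbar y$ is a uniformly smooth coordinate, and in this coordinate $\Theta(D)$ is a semiclassical multiplier. We may therefore use the semiclassical calculus [16].

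The principal symbol of $\mathcal T$ is purely imaginary, so
$$
|(\mathcal T\varphi,\varphi)|\le C_\iota|\varphi/\langle\xi\rangle|^2 .
$$
Modulo a bounded operator localized in $|\xi|\le3L$, we have $[Z,\mathcal T]=\mathrm{Op}(G)Z$. With $\mathcal U_L=\chi_L^2\mathcal U$, the Poisson bracket gives
$$
G=\Theta\,\mathcal U_L'+k\Theta'\,\mathcal U_L\frac{\partial_\xi h}h-(k\Theta)'\,\mathcal U_L\frac{b'}b .\tag{5.4}
$$
Also $[Z,\partial_s]=\gamma_0Z$, where by (4.1)
$$
\gamma_0=\beta(1-\xi b'/b)\ge\beta\langle\xi\rangle^{-2\delta}+\beta\Lambda\xi^2\langle\xi\rangle^{-4}.
$$

By Lemma 3.3 and $\xi\mathcal U\ge0$, the contribution of $\Lambda$ to (5.4) is nonnegative. Since $\mathcal U'(0)>0$ and $m>2$, the rest of $G$ is at least $-C\xi^2\langle\xi\rangle^{-4}$, with $C$ independent of $\Lambda,L,k_0,\delta$. We fix $\Lambda=C/\beta$, so that
$$
\gamma_0+G\ge\beta\langle\xi\rangle^{-2\delta}.\tag{5.5}
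$$
We also have $-c'(s)/c(s)\approx\ell_0^{2\delta}$. For small $\hbar$, the sharp Gårding inequality now gives
$$
\big((\gamma_0+\mathrm{Op}(G)-c'/c)\varphi,\varphi\big)\ge c_2|\varphi|_+^2,\tag{5.6}
$$
with $c_2>0$ independent of $c$ and $\iota$.

*The commutator with $E$.* For small real $\zeta$, let $E(\zeta)=e^{\zeta Z}Ee^{-\zeta Z}$. Then
$$
|E''(\zeta)\varphi|_-\le C\big(|\varphi|_++|Z\varphi|_+\big),
$$
with $C$ independent of $\iota$. For $\mathcal B$ this is (4.4). For $\mathcal T$ it follows, for small $\hbar$, from the uniform symbol bounds in Lemma 3.3. Thus $[Z,E]=(E(\zeta)-E)/\zeta+O(\zeta)$. Taking $\zeta=\iota^{1/2}$ shows that $[Z,E]$ satisfies (5.3) with $C\iota^{1/2}$ in place of $\iota$.

*Summation.* The Taylor coefficients of $\eta$ satisfy
$$
(\mathcal L\eta)_n=\partial_s\eta_n-n\frac{c'}c\eta_n-\mathcal B\eta_n+\sum_{j=1}^n\frac{c(s)^j}{j!}(\mathrm{ad}^j\mathcal L)\,\eta_{n-j},\qquad c(s)Z\eta_{n-1}=n\eta_n .
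$$
Take the inner product with $(n+1)^6\eta_n$ and sum over $n$. The terms are treated as follows.

1. We have $\partial_s\gamma=-2\delta\beta(\xi^2\langle\xi\rangle^{-2-2\delta}+\ell_0^{2\delta})$, while $\partial_s\log\omega_\delta$ and $\partial_s\log h$ are $O(\langle\xi\rangle^{-2}+\ell_0^2)$. After decreasing $c_2$ if necessary,
$$
(\partial_s\eta_n,\eta_n)\ge\tfrac12\tfrac d{ds}|\eta_n|^2+c_2|\eta_n|_+^2-C|\eta_n/\langle\xi\rangle|^2 .
$$
2. By (5.6), the term with $c'$ and the principal part of the term $j=1$ contribute at least $c_2n|\eta_n|_+^2$.
3. The terms with $E$ and $[Z,E]$ sum to at most $C(\iota/c+\iota^{1/2})|\eta|^2_{+,7/2}$, plus lower order terms.
4. By (4.4), the terms $j\ge2$ sum to at most $C\sum_{j\ge2}(Cc)^{j-1}|\eta|^2_{+,7/2}$. Here we also use $\mathrm{ad}^j\partial_s=(Z^{j-1}\gamma_0)Z$ and $|Z^j\gamma_0|\le C^{j+1}j!\,\gamma$.

All lower order terms are bounded by $C_\iota|\eta|_{+,3}\,Q+C_\iota Q^2$, where $Q^2=\sum_n(n+1)^6|\eta_n/\langle\xi\rangle|^2$. For small $c$ and $\varepsilon$, we have $Q^2\le2(\langle\xi\rangle^{-2}\eta,\eta)_3$. Choose $c$ small, then $\iota$ small, and then $M$ large. $\square$

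To remove the artificial damping, we use the limiting problem, whose operator is $\mathcal B_*=H^{-1}(B_*-\partial_th_*)$.

**Lemma 5.2.** *There is $\delta\in(0,1/10)$ such that, for every small constant radius $c$, the equation $\partial_s\eta=\mathcal B_*\eta+F$ on $s\in\mathbb R$ has a solution that is linear in $F$ and satisfies*
$$
\int_{\mathbb R}\ell_0^{-2\delta}\sum_n\|\eta_n\|^2_{L^2_{2\delta}}ds\lesssim\int_{\mathbb R}\ell_0^{-2\delta}\sum_n\|F_n\|^2_{L^2_{2\delta}}ds .
$$

**Proof.** In the variable $\xi$ the equation is autonomous, with generator $A=-\beta\xi\partial_\xi+\mathcal B_*$. Let $\mathcal H_a^J$ be the space with squared norm $\sum_{n\le J}\|\eta_n\|^2_{L^2_a}$. By Lemma 4.2(ii), $A$ is the transport operator $-(\beta\xi+\theta\mathcal U)\partial_\xi$ plus a bounded operator on $\mathcal H_a^J$. So $A$ generates a group.

Repeat the proof of Lemma 5.1 with $\Theta=\theta$ and without the cut-off, using Lemma 4.2(ii) in $L^2_{a+\delta}$. Now $E$ is bounded, so the sum over $n$ may stop at $J$. Integration by parts gives
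$$
(\beta\xi\partial_\xi\varphi,\varphi)_{L^2_a}\ge a\beta\|\varphi\|^2_{L^2_a}-C\|\varphi/\langle\xi\rangle\|^2_{L^2_a}.
$$
For $a\le1/4$ we obtain
$$
\mathrm{Re}\,(A\eta,\eta)_{\mathcal H_a^J}\le-\tfrac34a\beta\|\eta\|^2_{\mathcal H_a^J}+C\sum_{n\le n_0}\|\eta_n/\langle\xi\rangle\|^2_{L^2_a}.\tag{5.7}
$$
Here $C$ and $n_0$ do not depend on $J$, because the gain $c_2n$ absorbs the lower order terms for large $n$.

For $J>n_0$, the last form in (5.7) is compact. Thus, for some compact operator $K$, the resolvent of $A-K$ exists in the half-plane $\mathrm{Re}\,\mu>-3a\beta/4$ and tends strongly to zero as $|\mathrm{Im}\,\mu|\to\infty$. By the analytic Fredholm theorem, the spectrum of $A$ in this half-plane is a discrete set of eigenvalues. The resolvent of $A$ is bounded on every vertical line in the half-plane that misses them.

Apply this first with $a=1/4$ and one fixed $J=J_0$. Neither $A$ nor the space $\mathcal H_{1/4}^{J_0}$, up to equivalence of norms, depends on the parameters in $Z$. Choose $\delta\in(0,1/10)$ such that no eigenvalue has real part $-\delta\beta$.

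For $J\ge J_0$ we have $\mathcal H_{2\delta}^J\subset\mathcal H_{1/4}^{J_0}$. So for all large $J$, the resolvent in $\mathcal H_{2\delta}^J$ is bounded on the line $\mathrm{Re}\,\mu=-\delta\beta$. The Fourier transform in $s$ gives a unique solution with $e^{\delta\beta s}\eta\in L^2(\mathbb R;\mathcal H_{2\delta}^J)$, which is the same for all such $J$. Multiplying (5.7) by $e^{2\delta\beta s}$ and integrating gives a bound independent of $J$. Let $J\to\infty$. $\square$

With this $\delta$, define
$$
\|\eta\|_{\mathbb X}^2=\sup_{s\ge s_0}|\eta|_3^2+\int_{s_0}^\infty|\eta|^2_{+,7/2}\,ds,\qquad\|F\|_{\mathbb F}^2=\int_{s_0}^\infty|F|^2_{-,5/2}\,ds .
$$

**Lemma 5.3.** *Fix a small $c$. For small $\varepsilon$ and large $s_0$, the operator $\mathcal L$ has a linear right inverse $\mathcal R:\mathbb F\to\mathbb X$, bounded uniformly in $s_0$.*

No initial value is prescribed here. The right inverse selects it.

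**Proof.** *Step 1.* We solve
$$
(\mathcal L+M\langle\xi\rangle^{-2})\eta^1=F,\qquad\eta^1(s_0)=0,\qquad\|\eta^1\|_{\mathbb X}\lesssim\|F\|_{\mathbb F}.
$$
The bound is Lemma 5.1. For existence, approximate $F$ by data with radius $3c$, and add $-\mu Z^2$ to the operator, with $\mu>0$. On a bounded time interval, in the variable $\xi$ and with the fixed radius $3c$, this is a variational parabolic problem. It is solvable by Lions' theorem [17]. Since $(Z^2\eta,\eta)_3\le C|\eta|_3^2$, Lemma 5.1 allows us to pass to the limit $\mu\to0$.

*Step 2.* It remains to solve $\mathcal L\eta=M\langle\xi\rangle^{-2}\eta^1$ approximately. The function $\eta^1$ has one more derivative than the norm of $\mathbb F$ requires. For large $K$, set
$$
F^1=M\langle\xi\rangle^{-2}\,\pi^{-1/2}\int_{\mathbb R}e^{-\zeta^2}e^{\zeta Z/K}\eta^1\,d\zeta .
$$
Then
$$
\|F^1-M\langle\xi\rangle^{-2}\eta^1\|_{\mathbb F}\le CK^{-1}\|F\|_{\mathbb F},
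$$
and we fix $K$ so that $C/K\le1/4$. The Gaussian average is entire along the flow. Therefore $\langle\xi\rangle F^1$ is bounded in $\mathbb F$ by $C_K\|F\|_{\mathbb F}$, even with radius $4c$.

Extend $F^1$ by zero for $s<s_0$. Let $\eta^*$ be the solution from Lemma 5.2 with data $F^1$ and radius $4c$, and put $\eta^2=\eta^*/(1+z^2)$. Lemma 5.2 bounds the integral part of $\|\eta^2\|_{\mathbb X}$.

For the supremum, differentiate the squared norm of $\eta^*$ with radius $3c$ and measure
$$
\ell^{-1-2\delta}\min(1,j/\langle\xi\rangle)^{2\delta}\,dz,\qquad j\ge1 .
$$
This squared norm is integrable over $s\in\mathbb R$, and the factor containing $j$ decreases in $s$. By the equation, the derivative is bounded above by a function with integral at most $C_K\|F\|_{\mathbb F}^2$, uniformly in $j$. Integrating from $-\infty$ and letting $j\to\infty$ gives $\|\eta^2\|_{\mathbb X}\le C_K\|F\|_{\mathbb F}$.

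*Step 3.* The defect is
$$
\mathcal L\eta^2-F^1=\frac{\mathcal B_*\eta^*}{1+z^2}-\mathcal B\eta^2-\frac{z^2}{1+z^2}F^1 .
$$
Because of the additional decay of $F^1$, the last term is at most $C_K\ell_0\|F\|_{\mathbb F}$ in $\mathbb F$.

The first two terms are bounded by $C_K\|F\|_{\mathbb F}$ with radius $3c$. By (5.2), their part in $|\xi|>L$ is smaller by a factor $L^{-1}+\ell_0$. On $|\xi|<L$, their difference tends to zero in $L^2$ by Lemma 4.2(iii). Interpolation shows that the difference is small with radius $c(s)\le2c$.

Choose $L$ large, and then $\varepsilon$ small and $s_0$ large. We obtain $\|\mathcal L(\eta^1+\eta^2)-F\|_{\mathbb F}\le\frac12\|F\|_{\mathbb F}$. A Neumann series gives $\mathcal R$. $\square$

We can now state the main result in the original units.

**Theorem 5.4.** *Let $\mu_-,\mu_+,\sigma>0$ be arbitrary, and let $f=0$. Let $\beta$ and $H$ be given by Lemma 2.1 for $\theta=3\mu_-/(\mu_++3\mu_-)$. There is $\delta>0$ with the following property.*

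*For every sufficiently small $\varepsilon>0$, problem (2.1)–(2.3) has a classical solution on a finite interval $[0,T)$, with $R_\infty=\varepsilon$. For $t<T$, the radius $R(\cdot,t)$ is positive and real analytic, and $|R_z|\le C\varepsilon$. With $\tau=\sigma(T-t)/(2\mu_+)$ and $\ell_0=(\tau/\varepsilon)^\beta$,*
$$
R(z,t)=\tau H(z/\ell_0)\Big(1+O\big((\ell_0+|z|)^\delta\big)\Big)\qquad\text{for }|z|\le1 .\tag{5.8}
$$
*As $t\to T$, the following hold.*

*(i) The neck radius vanishes linearly:*
$$
\frac{\min_zR(z,t)}{T-t}\to\frac\sigma{4(\mu_++3\mu_-)(\beta+\theta)} .
$$

*(ii) The rescaled radius $\tau^{-1}R(\ell_0\xi,t)$ converges to $H$ in $C^\infty_{\rm loc}(\mathbb R)$.*

*(iii) The radius converges in $C^\infty_{\rm loc}(\mathbb R\setminus\{0\})$ to a positive function $R(\cdot,T)$, and $R(z,T)\sim\varepsilon H_\infty|z|^{1/\beta}$ as $z\to0$.*

*In particular, the inner phase is connected for $t<T$ and has exactly two components at $t=T$.*

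**Proof.** We work in the scaled units. By Lemma 4.1 and (5.2),
$$
\|(\tau/h)(V[h]-h_t)\|_{\mathbb F}\lesssim e^{-\delta\beta s_0},\qquad\|(\tau/h)\mathcal N_j(\eta^1,\dots,\eta^j)\|_{\mathbb F}\le C^j\prod_i\|\eta^i\|_{\mathbb X}.
$$
In the second bound, the factor with index $7/2$ in (4.5) is placed in $L^2$ in time, and the other factors in $L^\infty$.

Apply $\mathcal R$ to the right-hand side of (5.1). For large $s_0$, this defines a contraction on a ball of radius $Ce^{-\delta\beta s_0}$ in $\mathbb X$. Its fixed point solves (5.1). Put $T=\varepsilon e^{-s_0}$ and $R=h(1+\eta)$. By (4.2),
$$
|(\ell\partial_z)^j\eta|\le C_je^{-\delta\beta s_0}\min(\ell,1)^\delta\qquad\text{for all }j\ge0 .\tag{5.9}
$$
So $R\ge h/2>0$ for large $s_0$. For $t<T$, equation (5.1) shows that $\eta$ is continuous in time with values in every Sobolev space, and then that it is continuously differentiable. By elliptic regularity, the velocities and pressures are smooth up to the interface. Hence the solution is classical.

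Estimates (2.7) and (5.9) give the slope bound, (5.8) and (ii). They also give $\min R\sim\tau H(0)$, which is (i) after restoring the time scale. Away from $z=0$, the function $R_t=V[R]$ and all its $z$-derivatives are bounded up to time $T$, by Lemma 4.1 and (4.2). So $R$ converges there. The behaviour of the limit near zero follows from (5.8) and $H\sim H_\infty|\xi|^{1/\beta}$. $\square$

## 6 Conclusions

The two-phase Stokes problem with free slip between phases changes topology in finite time at every viscosity ratio, with surface tension as the only driving force. Along the way, the stationary problem remains uniformly stable in the weighted norms of Theorem 3.6. The constants in the pinch-off law come from a system of three ordinary differential equations, so the law can serve as a test for unfitted methods such as that of [1].

Two questions are left open. We have not shown that the profile is unique or that it attracts an open set of data, and Lemma 5.3 does not require either property. The case $f>0$ also needs a different argument. Friction enters the slender balance with relative size $f\ell_0^2/\tau$, which is unbounded for our profiles because $\beta<1/2$.
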